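\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,a4,hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\supp}{supp}
\newcommand\ii{\mathbf i}
\newcommand\R{\mathbb R}
\newcommand\EE{\mathbb E}
\newcommand\UU{\mathcal U}
\newcommand\RR{\mathcal R}
\newcommand\OO{\mathcal O}
\newcommand\DD{\mathcal D}
\newcommand\Ab{\mathcal A}
\newcommand\DO{\mathcal{DO}}
\newcommand\reg{\mathrm{reg}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title[Quantum ergodicity of filtered manifolds]
{On the quantum ergodicity of (2,3,5) distributions and other filtered manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the generic irreducible unitary representations of the osculating groups of a filtered manifold form a Poisson manifold in a canonical way.
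The high energy dynamics of a Rockland differential operator is given by the Hamiltonian flows of the eigenvalues of its Heisenberg principal symbol.
We prove an Egorov theorem and a quantum ergodicity theorem for these flows, without assuming any normal form.
For a (2,3,5) distribution the flows run along the abnormal curves.
This leads to a necessary and sufficient condition for strong quantum ergodicity of the sub-Laplacian, and to equidistribution results for the Rumin differential in middle degrees.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

By the theorem of Shnirelman, Zelditch, and Colin de Verdi\`ere \cite{Sh74,Z87,C85}, almost all Laplace eigenfunctions on a closed Riemannian manifold equidistribute if the geodesic flow is ergodic.
For a sub-Laplacian the geodesic flow is the wrong dynamics, because almost all eigenfunctions concentrate on the characteristic set.
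Colin de Verdi\`ere, Hillairet, and Tr\'elat \cite{CHT18} proved that the Reeb flow takes its place on contact 3-manifolds.
They asked what happens for other distributions, and what role the abnormal curves play.
Savale \cite{Sa19} treated quasi-contact 4-manifolds.
Related propagation results are due to Fermanian-Kammerer and Fischer \cite{FF21} for groups of Heisenberg type, and to Colin de Verdi\`ere and Letrouit \cite{CL22} for the Martinet distribution.
See also Montgomery \cite{M95}, and Benedetto's work on the Engel group and on contact metric manifolds.
All of these concern geometries with a local model.
To our knowledge, no substitute for the geodesic flow has been identified on a general filtered manifold.

In this paper we construct such a substitute, for every Rockland differential operator on every filtered manifold.
Our starting point is Haller's study \cite{H25} of the operator $S=\ii\star D_2$ obtained from the Rumin complex of a (2,3,5) distribution.
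He shows that the eta invariant of $S$ does not change when the distribution is deformed.
In his formula for the eta function of a nilmanifold the generic representations cancel, although they account for almost all eigenvalues.
We will see that this part of the spectrum does depend on the geometry of the distribution, through the dynamics of its abnormal curves.

Recall that a filtered manifold of depth $s$ is a manifold $M$ with subbundles $TM=T^{-s}M\supsetneq T^{-s+1}M\supseteq\dots\supseteq T^0M=0$ compatible with Lie brackets.
Every equiregular sub-Riemannian manifold is an example.
We write $\mathfrak t_xM$ for the osculating algebra at $x$, and $\mathcal T_xM$ for the osculating group.
A differential operator $A$ of Heisenberg order $k$ has a principal symbol $\sigma^k(A)$ with values in the enveloping algebras $\UU(\mathfrak t_xM)$, see \cite[\S2]{DH22}.
Let $Z$ denote the set of generic irreducible unitary representations of the osculating groups, as defined in Section~\ref{S:dual}, and let $\pr\colon Z\to M$ be the projection.
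A central symbol acts by scalars, so it defines a function on $Z$.

\begin{theorem}\label{T:poisson}
The set $Z$ is a smooth manifold.
The map $\pr$ is a submersion with dense image, and it is onto if $\mathfrak tM$ is locally trivial.
The filtration determines an integer $1\leq\ell\leq s$ and a nonzero Poisson bracket on $Z$, characterized as follows.
Let $A$ and $B$ be locally defined scalar differential operators of Heisenberg orders $k$ and $k'$.
Suppose that their commutators with every differential operator have order at least $\ell$ less than the sum of the orders.
Then
\[
	\{\sigma^k(A),\sigma^{k'}(B)\}=\sigma^{k+k'-\ell}\bigl(\ii[A,B]\bigr).
\]
\end{theorem}

Now let $M$ be closed and equipped with a volume density.
Let $P=P^*\geq0$ be a Rockland differential operator of Heisenberg order $\kappa>0$ on a Hermitian vector bundle, and put $p=\sigma^\kappa(P)$.
Let $0<\lambda_1\leq\lambda_2\leq\cdots$ be its nonzero eigenvalues, with orthonormal eigensections $\psi_j$.
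In every nontrivial irreducible unitary representation $\pi$, the operator $\pi(p)$ has discrete positive spectrum.
We put
\[
	\Sigma:=\{\pi\in Z:\text{$1$ is an eigenvalue of $\pi(p)$}\}.
\]
Let $\Sigma_\reg\subseteq\Sigma$ be the set of points near which this eigenvalue does not split.
There it continues to a smooth function $E$ on $Z$, with $\Sigma_\reg=\{E=1\}$ locally.
We let $\phi_t$ denote the local flow of the vector field $\{E,\cdot\}$ on $\Sigma_\reg$.

Consider unit sections $u_N$ and numbers $h_N\to0^+$ with $\|(h_N^\kappa P-1)^ku_N\|\to0$ for all $k\geq1$.
We will see that, along a subsequence, there is a unique measure $\mu$ on $Z$, carried by $\Sigma$ and of mass at most one, such that
\begin{equation}\label{E:mu}
	h_N^k\langle Au_N,u_N\rangle\to\int_Z\sigma^k(A)\,d\mu
\end{equation}
whenever $\sigma^k(A)$ is scalar, central, and zero in all irreducible unitary representations outside $Z$.
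We call $\mu$ the \emph{semiclassical measure}.

\begin{theorem}\label{T:egorov}
(a) If the $u_N$ are eigensections of $P$, then $\mu|_{\Sigma_\reg}$ is invariant under $\phi_t$.

(b) Suppose that the points of $\Sigma_\reg$ whose trajectory exists for all times have $\mu$-measure one.
Then $\exp(-\ii th_N^{\kappa-\ell}P)u_N$ has semiclassical measure $(\phi_t)_*\mu$, for every $t\in\R$.
\end{theorem}

The Plancherel measures of the osculating groups give rise to a probability measure $W$, the \emph{Weyl measure}, see \eqref{E:W} below.
Its image $W_M$ on $M$ is the normalized leading heat coefficient of $P$.
We call $P$ \emph{complete} if $W$-almost every point lies in $\Sigma_\reg$ and has a trajectory that exists for all times.
For real $f\in C^\infty(M)$, also regarded as a function on $Z$, we define measures on $\R$ by
\[
	\omega_{f,N}:=\frac1N\sum_{j=1}^N\sum_{k=1}^\infty
	|\langle f\psi_j,\psi_k\rangle|^2\,\delta_{(\lambda_k-\lambda_j)\lambda_j^{\ell/\kappa-1}}.
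\]
We call $P$ \emph{strongly quantum ergodic} if
\[
	\lim_{\varepsilon\to0}\limsup_{N\to\infty}\omega_{f,N}([-\varepsilon,\varepsilon])=0
	\qquad\text{whenever}\qquad\int f\,dW_M=0.
\]
This is quantum ergodicity together with the condition on nearly diagonal matrix elements considered by Zelditch \cite{Z90} and Sunada \cite{Su97}.

\begin{theorem}\label{T:QE}
Suppose $P$ is complete.
Then $\phi_t$ preserves $W$, and $\omega_{f,N}$ converges weakly to the measure $\omega_f$ determined by
\begin{equation}\label{E:corr}
	\int_\R e^{-\ii t\tau}\,d\omega_f(\tau)=\int_\Sigma f\cdot(f\circ\phi_t)\,dW.
\end{equation}
The operator $P$ is strongly quantum ergodic if and only if the projection to $M$ of $W$-almost every trajectory is equidistributed with respect to $W_M$.
In this case the measures $|\psi_j|^2$ converge weakly to $W_M$ along a subsequence of density one.
\end{theorem}

For the trivial filtration we have $Z=T^*M$ and $\ell=1$.
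For a contact manifold $Z$ is the symplectization and $\ell=2$, see Proposition~\ref{P:two}.
Thus Theorem~\ref{T:QE} contains the equidistribution statements of \cite{Sh74,Z87,C85} and \cite{CHT18}.

Suppose next that $\DD$ is a (2,3,5) distribution on a closed 5-manifold.
Thus every local frame $X_1,X_2$ of $\DD$ extends to a frame of $TM$ by
\begin{equation}\label{E:frame}
	X_3=[X_1,X_2],\qquad X_4=[X_1,X_3],\qquad X_5=[X_2,X_3].
\end{equation}
Such distributions have local invariants, hence no local model.
Let $g$ be a Euclidean metric on $\DD$, and take $X_1,X_2$ orthonormal.
Declaring $X_1,\dotsc,X_5$ orthonormal defines a graded metric on $\mathfrak tM$, the Popp volume on $M$, and a norm $|\xi|^2=\xi_4^2+\xi_5^2$ on the annihilator $[\DD,\DD]^\perp\subseteq T^*M$.
Here $\xi_a=\xi(X_a)$.
The abnormal extremals are the integral curves of the vector field
\[
	\Ab=\xi_5\hat X_1-\xi_4\hat X_2\qquad\text{on $[\DD,\DD]^\perp\setminus0$,}
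\]
where $\hat X$ denotes the Hamiltonian lift of $X$, see \cite{M02}.
Their projections are the abnormal curves.
There is one in each horizontal direction, and we parametrize it by arc length.
We call $g$ \emph{conservative} if $|\xi|$ is constant along abnormal extremals.

We call $P$ \emph{isotropic} if, in all these frames, $p$ is given by one and the same matrix over the enveloping algebra, up to unitary conjugation.
The sub-Laplacian is isotropic.
So is the Rockland operator $\Delta=(D_1D_1^*)^2+S^6$ of \cite{H25}, formed with the graded metric above and twisted by a unitary flat bundle.

\begin{theorem}\label{T:235}
(a) For a (2,3,5) distribution we have $\ell=1$ and $Z=([\DD,\DD]^\perp\setminus0)\times\R$.
If $\nu$ denotes the last coordinate, then
\begin{equation}\label{E:235}
	\{a,b\}=\partial_\nu a\cdot\Ab b-\Ab a\cdot\partial_\nu b.
\end{equation}
Hence every trajectory of $\phi_t$ projects into an abnormal curve, for every $P$.

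(b) If $g$ is conservative, then every isotropic $P$ is complete.
It is strongly quantum ergodic if and only if almost every abnormal curve is equidistributed with respect to the Popp volume.

(c) The sub-Laplacian of an arbitrary metric $g$ is complete.
It is strongly quantum ergodic if and only if $g$ is conservative and almost every abnormal curve is equidistributed with respect to the Popp volume.
\end{theorem}

\begin{corollary}\label{C:ex}
Let $(M,\DD,g)$ be one of the following.

(a) A (2,3,5) nilmanifold with a left invariant metric on $\DD$.

(b) The configuration space of two closed connected oriented surfaces rolling on each other, with Gauss curvatures satisfying $\max K_2<\min K_1$ and $K_1<0$.
The metric is $g=(K_1-K_2)^{2/3}g_0$, where $g_0$ measures the speed of the point of contact.

Then the eigenfunctions of the sub-Laplacian equidistribute with respect to the Popp volume along a subsequence of density one.
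The same holds for the eigensections of $S$ with nonzero eigenvalue, after twisting with any unitary flat bundle.
\end{corollary}

Part (a) is analogous to the equidistribution on flat tori and rational polygons \cite{MR12}.

A few words on the method.
Semiclassical differential operators form a deformation of the noncommutative algebra of Heisenberg symbols.
The center of the limit algebra then carries a Poisson bracket.
This construction is due to Hayashi \cite{Ha88}, see also \cite{BG03}.
By the work of Dixmier and Kirillov, the symbol algebra is generically a Weyl algebra over its center.
Derivations of Weyl algebras are inner, and inner derivations have expectation zero in eigenstates.
These two facts replace the normal forms used in earlier work.
Operator valued measures on the unitary dual were introduced for groups in \cite{FF20,FF21}, and the transport along eigenvalue bands follows the pattern of \cite{GMMP97}.

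We make no claim about trajectories that reach $\Sigma\setminus\Sigma_\reg$, or about the mass carried by non-generic representations.
The converse statements above concern strong quantum ergodicity only.

Section~\ref{S:dual} contains the proof of Theorem~\ref{T:poisson}.
In Section~\ref{S:reps} we construct semiclassical measures and the Weyl measure.
Theorems~\ref{T:egorov} and \ref{T:QE} are proved in Section~\ref{S:QE}, and the results on (2,3,5) distributions in Section~\ref{S:235}.

\section{The generic dual of a filtered manifold}\label{S:dual}

For open $U\subseteq M$ let $\DO^k$ denote the scalar differential operators on $U$ of Heisenberg order at most $k$.
With a formal variable $h$ put
\[
	\RR:=\bigoplus_{k\geq0}h^k\DO^k,\qquad\UU:=\RR/h\RR.
\]
The principal symbol identifies $\UU$ with the algebra of sections of bounded degree of the complexified bundle of enveloping algebras \cite[\S2]{DH22}.
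Let $\mathbb A_d$ denote the Weyl algebra of differential operators with polynomial coefficients on $\R^d$.
It is simple, its center is $\mathbb C$, and all its derivations are inner \cite[\S4.6]{D96}.

A \emph{chart} over $U$ consists of a central element $e=e^*\in\UU$ with $e_x\neq0$ for all $x$, and a $C^\infty(U)$-linear $*$-isomorphism
\begin{equation}\label{E:chart}
	\UU[e^{-1}]\cong\mathbb A_d\otimes\OO,\qquad\OO=C^\infty(U)[z_1,\dotsc,z_r][e^{-1}],
\end{equation}
under which $e$ is a real polynomial in $z$.
We require two things.
First, evaluation at a point $(x,z)\in U\times\R^r$ with $e(x,z)\neq0$ is the infinitesimal form of an irreducible unitary representation $\pi_{x,z}$ of $\mathcal T_xM$ on $L^2(\R^d)$, with space of smooth vectors $\mathcal S(\R^d)$.
Second, every irreducible unitary representation with $\pi(e_x)\neq0$ is equivalent to some $\pi_{x,z}$.
A representation is called \emph{generic} if it occurs in a chart.

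\begin{lemma}\label{L:charts}
Charts exist over a dense open subset of $M$.
If $\mathfrak tM$ is locally trivial, they exist near every point.
\end{lemma}

\begin{proof}
Let $c(x)$ denote the structure constants of $\mathfrak t_xM$ in an adapted frame.
Every nonempty open set contains a nonempty open set $U$ for which the Zariski closure $V$ of $c(U)$ is minimal.
Then $V$ is irreducible, and the preimage of a proper subvariety of $V\times\R^r$ is nowhere dense in $U\times\R^r$.
In the locally trivial case we may take $c$ constant near a given point.
Let $K$ be the function field of $V$, and $\mathfrak g$ the corresponding nilpotent Lie algebra over $K$.

We use the following facts from Kirillov's theory \cite{K62}, \cite[\S\S3.1, 4.1, 4.3, 4.6]{CG90}.
The coadjoint orbits in general position meet a certain linear subspace, with coordinates $z_1,\dotsc,z_r$, in exactly one point.
Each $z_i$, viewed as an invariant rational function, is a quotient of invariant polynomials.
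Induction from the Vergne polarization gives a representation $\pi_z$ on $L^2(\R^d)$ with smooth vectors $\mathcal S(\R^d)$, which maps the enveloping algebra onto $\mathbb A_d$.
The symmetrization of an invariant polynomial is central and acts by the value of the polynomial at $\ii z$.
The Plancherel measure is absolutely continuous in $z$.
Finally, an irreducible unitary representation is determined by its kernel in the enveloping algebra.

The cross section, the polarization and the formula for $\pi_z$ are obtained by linear algebra and the Campbell--Hausdorff formula.
Hence they are rational in $(c,z)$.
We obtain a homomorphism $\Theta\colon\UU(\mathfrak g)\to\mathbb A_d\otimes K(z)$ which specializes to $\pi_z$ outside a proper subvariety.
It is injective by the Plancherel theorem.
By Baire's theorem there is a degree $k$ such that, for a Zariski dense set of $(c,z)$, the generators of $\mathbb A_d$ are images under $\pi_z$ of elements of degree at most $k$.
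Thus the image of $\Theta$ spans the target over $K(z)$.
Every element of $K(z)$ is a quotient of images of central elements, so $\Theta$ becomes bijective after inverting the center.

Only finitely many denominators occur when $\Theta$ and its inverse are applied to generators.
Choose a central element $e=e^*$ whose inversion makes them invertible, together with an equation of the exceptional subvariety.
Shrink $U$ so that the denominators coming from $K$, and one coefficient of $e$, have no zeros.
This gives \eqref{E:chart} and the first requirement.
Since $\mathbb A_d$ is simple, an irreducible unitary representation with $\pi(e_x)\neq0$ has the same kernel as some $\pi_{x,z}$.
This gives the second one.
\end{proof}

The coordinates $z$ of one chart are quotients of central elements, hence smooth in every other chart.
Central elements separate the points of $Z$.
Thus $Z$ is a manifold.
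It is invariant under dilations, and its nonempty fibers have full Plancherel measure.

A central element $a\in\UU$ will be called \emph{$\ell$-liftable} if it has a lift $\tilde a\in\RR$ with $[\RR,\tilde a]\subseteq h^\ell\RR$.
Such a lift defines a derivation of $\UU$,
\[
	\delta_{\tilde a}(b):=\ii h^{-\ell}[B,\tilde a]\mod h,
\]
where $B\in\RR$ is any lift of $b$.
The $\ell$-liftable elements form a $*$-subalgebra, and
\begin{equation}\label{E:leibniz}
	\delta_{\tilde a\tilde b}=a\,\delta_{\tilde b}+b\,\delta_{\tilde a}.
\end{equation}
For $\ell$-liftable $a,b$ we put $\{b,a\}:=\delta_{\tilde a}(b)$.
This is skew and does not depend on the lift of $b$, hence on neither lift.
By the Jacobi identity for commutators it is $\ell$-liftable again, and it defines a real Poisson bracket.

We call $\ell$ \emph{admissible} if the following holds in every chart.
Some positive power $c$ of $e$ is $\ell$-liftable.
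For each $a\in\OO$ and all large $k$ the element $c^ka$ is $\ell$-liftable, with a lift of compact support in $U$ if $a$ has compact support in $U$.
Clearly $\ell=1$ is admissible.

For admissible $\ell$ the bracket extends to $\OO$ by the quotient rule.
A derivation from $\OO$ to the smooth functions on the chart is a vector field, by Hadamard's lemma.
Hence the bracket is given by a smooth Poisson tensor.
These tensors agree on overlaps, because the bracket of liftable elements does not refer to a chart.

\begin{lemma}\label{L:inner}
Let $\ell$ be admissible and let $\tilde a$ be as above.
In every chart there is $b_a\in\UU[e^{-1}]$ such that
\[
	\delta_{\tilde a}(b)=\{b,a\}+[b,b_a],\qquad b\in\UU.
\]
Here $\{\cdot,a\}$ acts on the second factor of $\mathbb A_d\otimes\OO$.
\end{lemma}

\begin{proof}
The derivation $\delta_{\tilde a}$ extends to $\UU[e^{-1}]$ and agrees with $\{\cdot,a\}$ on $\OO$.
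The difference is an $\OO$-linear derivation of $\mathbb A_d\otimes\OO$.
As $\mathbb A_d$ is finitely generated and has only inner derivations, the difference is inner.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:poisson}]
We first show that $\ell+1$ is admissible if $\ell$ is admissible and has zero bracket.
Let $a$ be $\ell$-liftable.
By Lemma~\ref{L:inner} and \eqref{E:leibniz}, the derivation associated with $\tilde c^k\tilde a$ is $[\cdot,b]$, where $b=c^kb_a+kc^{k-1}ab_c$.
For large $k$ we have $b\in\UU$.
If $B$ lifts $b$, then $\tilde c^k\tilde a+\ii h^\ell B$ is central modulo $h^{\ell+1}$.
If $\tilde a$ has compact support, we may multiply $B$ by a cutoff function equal to one near that support.
Applying this also to $a=1$ proves the claim.

Next we show that $\ell\leq s$ for every admissible $\ell$.
Since $\UU$ has central elements of positive degree, there is an $\ell$-liftable element with a nonzero component of some degree $k\geq1$.
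The algebra $\RR$ is graded.
So there is $A\in\DO^k$ with $\sigma^k(A)\neq0$ and $[A,u]\in\DO^{k-\ell}$ for all functions $u$.
Choose privileged coordinates \cite{B96} at a point $x$ where the symbol is nonzero.
There is a monomial $q$ of weighted degree $k$ with $(Aq)(x)\neq0$.
Write $q=uq'$ with a coordinate $u$, so that $q'$ has weighted degree at least $k-s$.
Then $([A,u]q')(x)=(Aq)(x)\neq0$, and therefore $k-\ell\geq k-s$.

Let $\ell$ be the largest admissible integer.
By the first step its bracket is nonzero.
The remaining assertions follow from Lemma~\ref{L:charts}.
\end{proof}

From now on $\ell$ denotes this integer, and liftable means $\ell$-liftable.
The next result serves as an illustration and is not needed later.

\begin{proposition}\label{P:two}
Let $s=2$ and $H=T^{-1}M$.
Suppose that at every point some $\xi\in H^\perp$ has nondegenerate Levi form $\xi([\cdot,\cdot])$ on $H$.
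Then $\ell=2$, and $Z$ is the set of these $\xi$, with the symplectic structure induced from $T^*M$.
\end{proposition}

\begin{proof}
A symplectic basis for the Levi form can be chosen rationally in $\xi$.
Together with the Stone--von Neumann theorem this gives the charts.

Let $X_j$ be a frame of $H$, with momenta $H_j\in C^\infty(T^*M)$.
Let $\mathcal B\subseteq\RR$ be generated by the functions and the operators $-\ii h^2V$, for vector fields $V$.
These are the ordinary semiclassical operators with parameter $h^2$.
If $A\in\mathcal B$ has ordinary symbol $a$, then its class in $\UU$ is $a|_{H^\perp}$.
In this proof braces denote the bracket of $T^*M$.

If $a|_{H^\perp}$ is divisible by the square of the determinant of the Levi form, the equations
\[
	\{H_j,a\}+\sum_k\{H_j,H_k\}c_k=0\qquad\text{on $H^\perp$}
\]
have polynomial solutions $c_k$.
Choose $C_k\in\mathcal B$ with these symbols and put $\tilde a=A+h\sum_kC_k(-\ii hX_k)$.
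Modulo $h^2$ this commutes with $\mathcal B$ and with all $hX_j$, hence with $\RR$.
Thus $2$ is admissible.
For $B\in\mathcal B$ with symbol $b$, the class of $\ii h^{-2}[\tilde a,B]$ is $\{a,b\}+\sum_kc_k\{H_k,b\}$.
This is the Dirac bracket of the submanifold $\{H_j=0\}$.
\end{proof}

For the sub-Laplacian of a metric compatible with a contact form in dimension $2d+1$ we get $E=(2k+d)|\xi|$, $k\geq0$.
So $\phi_t$ is the Reeb flow, run at constant speeds.

\section{Quasimodes in irreducible unitary representations}\label{S:reps}

Let $P$ be as in the introduction.
We work in local orthonormal frames of the bundle and use matrices over $\RR$ and $\UU$ without further mention.
For $A\in\RR$ we write $A_h$ for its value at $h\in(0,1]$.
The powers of $P+1$ belong to the Heisenberg calculus \cite[Thm~2]{DH20}, and operators of order zero are bounded \cite{DH22}.
Hence, for compactly supported $A\in\RR$ there are $C$ and $k$ such that
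\begin{equation}\label{E:est}
	\|A_hu\|\leq C\|(h^\kappa P+1)^ku\|,\qquad0<h\leq1.
\end{equation}

Choose an adapted frame $X_a$ with weights $w_a$, and let $\exp_x(v)$ be the time one flow of $\sum_av_aX_a$.
Put $h\cdot v=(h^{w_a}v_a)_a$.
The pullbacks of the fields $h^{w_a}X_a$ under $v\mapsto\exp_x(h\cdot v)$ converge smoothly, locally uniformly in $x$, to the left invariant fields of $\mathcal T_xM$, see \cite{B96,EY17}.
Rescaling \eqref{E:est} in this way gives the same inequality in the regular representation of $\mathcal T_xM$.
Nilpotent groups are amenable, so it passes to all unitary representations:
\begin{equation}\label{E:est.pi}
	\|\pi(a_x)v\|\leq C\|(\pi(p_x)+1)^kv\|.
\end{equation}
Here $a$ is the class of $A$, $v$ is a smooth vector, and $C,k$ do not depend on $x$ and $\pi$.
In particular, $\pi(a_x)$ is uniformly bounded on $\ker(\pi(p_x)-1)$.
We also use the standard facts that $\pi(p_x)$ is essentially self-adjoint on the smooth vectors, and that these are the vectors in the domains of all its powers, cf.~\cite[Ch.~4]{FR16} and \cite{DH20}.

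\begin{lemma}\label{L:bands}
The set $\Sigma$ is closed in $Z$, and $\Sigma_\reg$ is a smooth hypersurface.
The function $E$ is smooth.
In a chart, with $p_\zeta=\pi_\zeta(p)$ and eigenprojection $\Pi_\zeta$, we have
\begin{equation}\label{E:FH}
	\Pi_\zeta\,(dp_\zeta)\,\Pi_\zeta=dE\cdot\Pi_\zeta.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{E:chart} and \eqref{E:est.pi}, the norms $\|(p_\zeta+1)^kv\|$ define the topology of $\mathcal S(\R^d)$, locally uniformly in $\zeta$.
So the resolvents of $p_\zeta$ are equicontinuous on $\mathcal S(\R^d)$, away from the spectrum.
The coefficients of $p_\zeta$ are smooth in $\zeta$.
By the resolvent identity, the resolvents are smooth families of operators on $\mathcal S(\R^d)$.

For large $k$ the operators $(p_\zeta+1)^{-k}$ map the unit ball of $L^2$ into a fixed compact set.
Being self-adjoint and strongly continuous in $\zeta$, they are norm continuous.
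Hence the eigenvalues are continuous, and the Riesz projections are smooth of locally constant rank.
Differentiating $p_\zeta\Pi_\zeta=E\Pi_\zeta$ gives \eqref{E:FH}.
Finally, $dE\neq0$ because $E$ is homogeneous of degree $\kappa$ under dilations.
\end{proof}

It is convenient to allow averages.
A \emph{quasimode} is a sequence of random pairs $(h_N,u_N)$ such that $h_N\to0$ uniformly, $\EE\|u_N\|^2$ is bounded, and
\[
	\EE\|(h_N^\kappa P-1)^ku_N\|^2\to0,\qquad k\geq1.
\]
We often omit the index $N$.
Multiplication by a smooth function preserves quasimodes, since its commutator with $h^\kappa P$ lies in $h\RR$.
By \eqref{E:est} and separability we may pass to a subsequence along which $\EE\langle A_hu,u\rangle$ converges for all compactly supported $A\in\RR$.
The limit depends only on the class $a\in\UU$ and will be denoted by $L(a)$.
Its restriction to functions is a measure $m$ on $M$.

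\begin{proposition}\label{P:measure}
For $m$-almost every $x$ there are a probability measure $\mu_x$ on the unitary dual of $\mathcal T_xM$ and positive operators $\Gamma_{x,\pi}$ of trace one on $\ker(\pi(p_x)-1)$ such that
\begin{equation}\label{E:L}
	L(a)=\iint\tr\bigl(\pi(a_x)\Gamma_{x,\pi}\bigr)\,d\mu_x(\pi)\,dm(x).
\end{equation}
\end{proposition}

\begin{proof}
The statement is local.
Put $u_x(v)=u(\exp_x(h\cdot v))$.
Each derivative of $u_x$ at $v$ is a combination, with locally bounded coefficients, of values of sections $B_hu$ at $\exp_x(h\cdot v)$, where $B\in\RR$.
For fixed $v$ the map $x\mapsto\exp_x(h\cdot v)$ is a diffeomorphism tending to the identity.
Apply Sobolev's inequality in $v$, and then \eqref{E:est} to the quasimode $\chi u$.
For every real cutoff function $\chi$ this gives
\begin{equation}\label{E:sup}
	\limsup_N\EE\int\chi(x)^2\sup_{|v|\leq R}|\partial^\alpha u_x(v)|^2\,dx\leq C_{\alpha,R}\int\chi^2\,dm.
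\end{equation}
Hence, along a subsequence, the measures $\EE\bigl(u_x(v)u_x(w)^*\bigr)dx$ converge weakly, with all derivatives in $(v,w)$, to a limit of the form $K_x(v,w)\,dm(x)$.
For almost every $x$, the function $K_x$ is a smooth positive definite matrix valued kernel.

If $y=\exp_x(h\cdot w)$, then $\exp_x(h\cdot v)=\exp_y(h\cdot v')$, where $v'=w^{-1}v+O(h)$ and the product is that of $\mathcal T_yM$.
Changing the variable from $x$ to $y$ and using \eqref{E:sup}, we obtain $K_x(v,w)=K_x(w^{-1}v,0)$.
Thus $K_x$ is a matrix coefficient of a unitary representation $\rho_x$ of $\mathcal T_xM$ and a column $\Omega_x$ of smooth vectors.
We have $\|\Omega_x\|=1$ by the definition of $m$.

Up to an error $O(h)$ controlled by \eqref{E:sup}, $(A_hu)(x)$ is the left invariant operator $a_x$ applied to $u_x$ at $v=0$.
Therefore
\[
	L(a)=\int\langle\rho_x(a_x)\Omega_x,\Omega_x\rangle\,dm(x).
\]
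Taking $a=\chi^2(p-1)^2$ shows that $\rho_x(p_x)\Omega_x=\Omega_x$ almost everywhere.
It remains to decompose $\rho_x$ into irreducible representations, for each $x$ separately, and to take partial traces over the multiplicity spaces.
\end{proof}

By \eqref{E:est.pi}, central elements are bounded on the support of $\mu_x$, uniformly for $x$ in compact sets.
By the Weierstrass theorem, the restriction of $\mu_x$ to a chart is therefore determined by the integrals of central elements divisible by $e$.
In particular it depends measurably on $x$.
We put $\mu:=\int\mu_x|_Z\,dm(x)$.
This measure is determined by \eqref{E:mu}, is carried by $\Sigma$, and satisfies
\begin{equation}\label{E:mass}
	\pr_*\mu\leq m.
\end{equation}
Multiplying the quasimode by a smooth function $f$ multiplies $\mu$ and $m$ by $|f|^2$.

The product of a density on $M$ with the corresponding Plancherel measures is a canonical measure $d\pi$ on the union of all unitary duals.
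Let $n$ be the homogeneous dimension.
Consider the pairs $(\pi,E)$ where $E$ is an eigenvalue of $\pi(p)$, counted with multiplicity.
By a dilation, each pair can be written as a pair $(\pi',1)$ together with the number $E>0$.
By homogeneity there are a constant $c_0>0$ and a probability measure $W$ such that
\begin{equation}\label{E:W}
	d\pi\otimes(\text{counting measure})=c_0\,dW(\pi')\,d(E^{n/\kappa}).
\end{equation}

\begin{proposition}\label{P:weyl}
Choose $j$ uniformly at random in $\sqrt N<j\leq N$, and put $(h_N,u_N)=(\lambda_j^{-1/\kappa},\psi_j)$.
This quasimode has $m=W_M$ and $\mu=W|_Z$.
More precisely, $L(a)$ is the integral over $W$ of the normalized trace of $\pi(a)$ on $\ker(\pi(p)-1)$.
\end{proposition}

\begin{proof}
Let $A$ have order $k$ and symbol $a$, and denote the latter integral by $W(a)$.
By the heat asymptotics \cite[Thm~1]{DH20}, \cite[Lemma~2.18]{H22} and the Plancherel formula,
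\[
	\lim_{t\to0}t^{(n+k)/\kappa}\tr\bigl(Ae^{-tP}\bigr)
	=\int\tr\bigl(\pi(a)e^{-\pi(p)}\bigr)\,d\pi
	=c_0W(a)\int_0^\infty E^{k/\kappa}e^{-E}\,d(E^{n/\kappa}).
\]
For $A=1$ this gives $\#\{\lambda_j\leq\lambda\}\sim c_0\lambda^{n/\kappa}$.
The numbers $\lambda_j^{-k/\kappa}\langle A\psi_j,\psi_j\rangle$ are bounded by \eqref{E:est}.
Add a constant to make their real and imaginary parts positive.
Karamata's theorem and summation by parts then show that their mean value is $W(a)$.
\end{proof}

\section{Quantum ergodicity on filtered manifolds}\label{S:QE}

For a quasimode $(h,u)$ put
\[
	u(t):=\exp\bigl(-\ii th^{-\ell}(h^\kappa P-1)\bigr)u.
\]
This is again a quasimode, also if $t$ is random.

\begin{proposition}\label{P:transport}
Along a subsequence, $u(t)$ has a semiclassical measure $\mu_t$ for every $t$.
These measures are vaguely continuous in $t$, and
\begin{equation}\label{E:transport}
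	\frac d{dt}\int a\,d\mu_t=\int\{E,a\}\,d\mu_t,\qquad a\in C_c^\infty(\Sigma_\reg).
\end{equation}
\end{proposition}

\begin{proof}
Fix a chart over a coordinate patch $U$ with coordinates $x_i$, and a real $\chi\in C_c^\infty(U)$.
For large $k$ the elements
\[
	y_0=c^k\chi,\qquad y=(y_1,y_2,\dotsc)=(c,\,c^kx_i,\,c^kz_i)
\]
are liftable, and $y_0$ has a lift of compact support.
Fix lifts and denote the associated derivations by $\delta_0,\delta_1,\dotsc$
For a polynomial $q$, let $\tilde a$ be the lift of $a=y_0q(y)$ obtained by multiplying these lifts.
Then
\begin{equation}\label{E:heis}
	\frac d{dt}\,\EE\langle\tilde a_hu(t),u(t)\rangle
	=\EE\bigl\langle\ii h^{-\ell}[h^\kappa P,\tilde a]_hu(t),u(t)\bigr\rangle.
\end{equation}
The operator on the right lies in $\RR$.
By \eqref{E:leibniz}, its class is
\[
	q(y)\,\delta_0(p)+y_0\sum_{i\geq1}\partial_iq(y)\,\delta_i(p).
\]
So \eqref{E:heis} is bounded, uniformly in $t$ and $N$.
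Apply the Arzel\`a--Ascoli theorem to countably many charts, cutoffs and polynomials.
Along a subsequence the moments $\EE\langle\tilde a_hu(t),u(t)\rangle$ converge, locally uniformly in $t$.
They determine the measures $\mu_t$, and give their continuity.

Let $\theta\in C_c^\infty(\R)$ be a probability density.
Apply Proposition~\ref{P:measure} to $u(t)$, with $t$ random of law $\theta$.
Comparing moments, we see that the semiclassical measure of this quasimode is $\int\theta(t)\mu_t\,dt$.
Let $m,\mu_x,\Gamma$ be its data, and put $\gamma_i=\tr(\pi(\delta_i(p))\Gamma)$.
Integrating \eqref{E:heis} against $\theta$ and passing to the limit gives
\begin{equation}\label{E:weak}
	-\iint\theta'(t)\,y_0q(y)\,d\mu_t\,dt
	=\iint\Bigl(q(y)\gamma_0+y_0\sum_{i\geq1}\partial_iq(y)\gamma_i\Bigr)\,d\mu_x\,dm.
\end{equation}
The integrands are supported over a compact subset of $U$.
There $y_i$ and $\gamma_i$ are bounded, by \eqref{E:est.pi}.
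Approximating in $C^1$ on a compact set, we conclude that \eqref{E:weak} holds for all smooth $q$.

At a point of $\Sigma_\reg$ in the chart, Lemma~\ref{L:inner} gives
\[
	\gamma_i=\tr\bigl(\{p,y_i\}\Gamma\bigr)+\tr\bigl([p,b_{y_i}]\Gamma\bigr).
\]
The last term vanishes because $p\Gamma=\Gamma=\Gamma p$.
By \eqref{E:FH} we obtain $\gamma_i=\{E,y_i\}$.

Now let $a$ be a smooth function with compact support in the chart, such that $\supp a\cap\Sigma\subseteq\Sigma_\reg$.
Choose $\chi=1$ over $\supp a$, and $\beta\in C_c^\infty(\R\setminus0)$ equal to one near $c(\supp a)$.
Use the function
\[
	q(y)=\beta(c)\,c^{-k}\,a\bigl(c^{-k}y_2,\,c^{-k}y_3,\dotsc\bigr),\qquad c=y_1.
\]
Then $y_0q(y)=a$.
Moreover, $q$ and its derivatives vanish at the image of every representation outside $\supp a$.
Thus \eqref{E:weak} becomes
\[
	-\iint\theta'(t)\,a\,d\mu_t\,dt=\iint\theta(t)\{E,a\}\,d\mu_t\,dt.
\]
A partition of unity completes the proof.
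\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:egorov}]
We prove both parts for arbitrary quasimodes.
In (b) the assumption then reads that the complete trajectories have $\mu$-measure $\lim\EE\|u\|^2$.

For eigensections $u(t)$ differs from $u$ by a phase, so $\mu_t=\mu$.
Then \eqref{E:transport} is the assertion of (a).

For (b), let $a\in C_c^\infty(\Sigma_\reg)$ be supported in the domain of $\phi_{-t}$.
By \eqref{E:transport}, the integral $\int a\circ\phi_{t-t'}\,d\mu_{t'}$ does not depend on $t'$ between $0$ and $t$.
Hence $\mu_t\geq(\phi_t)_*\mu$.
By assumption the right hand side has mass $\lim\EE\|u\|^2=\lim\EE\|u(t)\|^2$.
In view of \eqref{E:mass} we have equality, and also
\begin{equation}\label{E:base}
	\EE\langle fu(t),u(t)\rangle\to\int f\circ\phi_t\,d\mu,\qquad f\in C^\infty(M).
\end{equation}
The limits do not depend on the subsequence chosen in Proposition~\ref{P:transport}.
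\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:QE}]
By Proposition~\ref{P:weyl} and Theorem~\ref{T:egorov}(a), the measure $W$ is invariant.
With $j$ random as in Proposition~\ref{P:weyl} and $\alpha\in\mathbb C$, consider the quasimode $u=(1+\alpha f)\psi_j$.
It has semiclassical measure $|1+\alpha f|^2W$, and no mass is lost.
By \eqref{E:base},
\[
	\EE\langle fu(t),u(t)\rangle\to\int(f\circ\phi_t)\,|1+\alpha f|^2\,dW.
\]
Both sides are polynomials of degree one in each of $\alpha$ and $\bar\alpha$.
The evolution fixes $\psi_j$.
Comparing the coefficients of $\alpha$ therefore gives
\[
	\EE\bigl\langle\exp\bigl(-\ii th^{-\ell}(h^\kappa P-1)\bigr)f\psi_j,f\psi_j\bigr\rangle
	\to\int f\cdot(f\circ\phi_t)\,dW.
\]
The indices $j\leq\sqrt N$ and the finite dimensional kernel of $P$ contribute $o(1)$.
So the left hand side is the Fourier transform of $\omega_{f,N}$, up to $o(1)$.
L\'evy's continuity theorem gives $\omega_{f,N}\to\omega_f$.

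Let $f^*$ denote the time average of $f$ along $\phi_t$.
By weak convergence and the mean ergodic theorem,
\[
	\lim_{\varepsilon\to0}\limsup_{N\to\infty}\omega_{f,N}([-\varepsilon,\varepsilon])
	=\omega_f(\{0\})=\int|f^*|^2\,dW.
\]
By Birkhoff's theorem and separability, this vanishes for all $f$ of mean zero if and only if almost every trajectory is equidistributed in $M$.
In that case
\[
	\frac1N\sum_{j\leq N}|\langle f\psi_j,\psi_j\rangle|^2\leq\omega_{f,N}(\{0\})\to0
\]
for all such $f$.
The usual diagonal argument \cite{C85} yields the subsequence of density one.
\end{proof}

\section{Quantum ergodicity of (2,3,5) distributions}\label{S:235}

\begin{proof}[Proof of Theorem~\ref{T:235}(a)]
Use a frame as in \eqref{E:frame}, with weights $1,1,2,3,3$.
Put $\xi_a=-\ii h^{w_a}X_a\in\RR$, and use the same letters for the classes in $\UU$.
The elements $\xi_4$, $\xi_5$ and
\[
	\nu=\tfrac12\xi_3^2+\xi_1\xi_5-\xi_2\xi_4
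\]
are central in $\UU$, and $\nu$ is the same for all orthonormal frames $X_1,X_2$.
A chart with $e=\xi_4$ and coordinates $(\xi_4,\xi_5,\nu)$ is given by
\begin{equation}\label{E:rep}
	\xi_1\mapsto-\ii\partial_\theta,\qquad
	\xi_3\mapsto\xi_4\theta,\qquad
	\xi_2\mapsto\xi_4^{-1}\bigl(\tfrac12\xi_4^2\theta^2-\ii\xi_5\partial_\theta-\nu\bigr),
\end{equation}
on $L^2(\R,d\theta)$, and there is a similar chart with $e=\xi_5$.
These are Dixmier's generic representations, cf.~\cite[\S4]{H25}.
The remaining ones are scalar, or come in pairs of Schr\"odinger representations with the same central character.
So they belong to no chart, and $Z$ is as stated.

We compute the bracket for $\ell=1$.
For a vector field $V$ put $\xi_V=-\ii h^3V$.
Its class is the function $\xi\mapsto\xi(V)$ on $[\DD,\DD]^\perp$.
Functions $f$ on $M$ and the operators $\xi_V$ commute with each other, and with $\xi_3$, modulo $h^2$.
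For $i=1,2$ we have
\[
	\ii[\xi_i,f]=hX_if,\qquad\ii[\xi_i,\xi_V]=h\xi_{[X_i,V]}.
\]
Hence the functions on $[\DD,\DD]^\perp$ have vanishing brackets with each other, and $\{\nu,b\}=\Ab b$ for each such function $b$.
This is \eqref{E:235}.
As the bracket is nonzero, $2$ is not admissible.
\end{proof}

Let $P$ be isotropic, and put $\tau=\nu|\xi|^{-4/3}$.
By a rotation of the frame and a dilation, the eigenvalues of $\pi(p)$ take the form
\begin{equation}\label{E:bands}
	|\xi|^{\kappa/3}e_k(\tau),\qquad k=0,1,2,\dotsc,
\end{equation}
where $e_k(\tau)$ are the eigenvalues in the representation \eqref{E:rep} with $(\xi_4,\xi_5,\nu)=(1,0,\tau)$.
There $\tau$ enters only by subtracting a constant from $\xi_2$.
So $\pi(p)$ is a polynomial in $\tau$ whose nonconstant terms have order less than $\kappa$.
It is a self-adjoint holomorphic family of type (A) with compact resolvent.
By Rellich's theorem \cite[Thm~VII.3.9]{K76}, the $e_k$ can be chosen real analytic on $\R$.

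Applying \eqref{E:est.pi} to $\nu$ and using homogeneity, we get $|\tau|\leq Ce_k(\tau)^{4/\kappa}$.
In particular, no $e_k$ is constant.
Hence only countably many $\tau$ are critical points of a branch or crossings of two distinct branches.

The Plancherel measure is a constant multiple of $d\xi_4\,d\xi_5\,d\nu$.
So on the $k$-th branch, $W$ is the product of the Popp volume, the angle measure for $\xi/|\xi|$, and a positive density in $\tau$.
In particular $W_M$ is the normalized Popp volume.

\begin{proof}[Proof of Theorem~\ref{T:235}(b)]
If $g$ is conservative, then $\Ab E=0$ by \eqref{E:bands}.
Thus $\{E,\cdot\}=\partial_\nu E\cdot\Ab$ preserves $|\xi|$ and $\nu$.
For all but countably many $\tau$, the trajectory stays in $\Sigma_\reg$ and follows an abnormal curve at constant nonzero speed.
Hence $P$ is complete.
The map $\xi\mapsto-\xi$ reverses abnormal curves, so the sign of the speed does not matter.
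Now apply Theorem~\ref{T:QE}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:235}(c)]
For the sub-Laplacian, $e_0<e_1<\cdots$ are the eigenvalues of Montgomery's operator \cite{M95},
\[
	-\partial_\theta^2+(\theta^2/2-\tau)^2.
\]
They are simple, so $\Sigma_\reg=\Sigma$.
By \eqref{E:FH}, $e_k'$ is the expectation of $-2(\theta^2/2-\tau)$.
Hence $|e_k'|\leq2\sqrt{e_k}$, and $e_k'<0$ for $\tau\leq0$.

Along a trajectory, $\xi$ follows the complete vector field $\Ab/|\xi|$ with velocity
\[
	|\xi|\,\partial_\nu E=|\xi|^{1/3}e_k'(\tau)\in[-2,2].
\]
Since $\nu$ is bounded on $\Sigma$, all trajectories exist for all times.
In view of (b) and Theorem~\ref{T:QE}, it remains to show that $g$ is conservative if almost every trajectory is equidistributed.

Put $c_1=\max_\tau e_0(\tau)^{-3/2}$.
Then $|\xi|\leq c_1$ on $\Sigma$, and every $\xi$ with $0<|\xi|<c_1$ occurs on $\Sigma$.
Suppose that some abnormal extremal satisfies
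\begin{equation}\label{E:valley}
	|\xi(t_2)|<\min\bigl(|\xi(t_1)|,|\xi(t_3)|\bigr)\qquad\text{for some $t_1<t_2<t_3$.}
\end{equation}
Rescale it so that $c_1$ lies strictly between the two sides.
Then every trajectory starting over a neighborhood of $\xi(t_2)$ is confined to a compact arc of an abnormal curve.
These trajectories have positive measure and are not equidistributed.
So \eqref{E:valley} never occurs.

Suppose that $g$ is not conservative.
The function $\Ab|\xi|$ is odd and homogeneous.
Hence the points on the lowest branch of $\Sigma$ with $\Ab|\xi|>0$ and $\tau<0$ form a nonempty open set.
Consider such a point, with covector $\xi(0)$ and parameter $\tau_0$.
As \eqref{E:valley} is excluded, we have $|\xi(t)|\leq|\xi(-\varepsilon)|<|\xi(0)|$ for all small $\varepsilon>0$ and all $t\leq-\varepsilon$.

While $\tau<0$, the trajectory moves backwards along this extremal.
Then $|\xi|\leq|\xi(0)|$, so $e_0(\tau)\geq e_0(\tau_0)$, and thus $\tau\leq\tau_0$.
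Consequently the trajectory moves backwards forever, and $|\xi|$ never returns close to its initial value.
This contradicts Poincar\'e's recurrence theorem for the invariant probability measure $W$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:ex}]
We first verify the hypotheses of Theorem~\ref{T:235}(b).

In case (a) use a left invariant frame.
Then $\Ab\xi_4=\Ab\xi_5=0$, so $g$ is conservative.
The abnormal curves are the orbits of the horizontal one-parameter subgroups.
By Green's theorem \cite{AGH63}, such an orbit is equidistributed if its projection to the abelianized 2-torus is irrational.
This holds for all but countably many directions.

In case (b) let $Y$ be the product of the two unit tangent bundles.
On the $i$-th factor we have the standard frame $A_i,B_i,R_i$, where $A_i$ generates the geodesic flow and
\[
	[R_i,A_i]=B_i,\qquad[R_i,B_i]=-A_i,\qquad[A_i,B_i]=K_iR_i.
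\]
The manifold $M$ is the quotient of $Y$ by the flow of $R_1+R_2$.
The distribution $\DD$ is the image of the span of $A=A_1+A_2$ and $B=B_1+B_2$, and these fields are orthonormal for $g_0$.
Put $k=K_1-K_2>0$.
Modulo the preceding terms of the filtration and $R_1+R_2$,
\[
	[A,B]\equiv kR_1,\qquad[A,[A,B]]\equiv-kB_1,\qquad[B,[A,B]]\equiv kA_1.
\]
Hence $\DD$ is a (2,3,5) distribution.

Let $\alpha=\alpha_1-\alpha_2$ be the difference of the canonical contact forms.
The map $(y,r)\mapsto r\alpha_y$ identifies $Y\times\R_{>0}$ with $[\DD,\DD]^\perp\setminus0$, and the tautological form with $r\alpha$.
The field $A$ lies in the kernel of $d(r\alpha)$, and $\Ab$ spans this kernel.
So the abnormal extremals are the orbits of $A$, with $r$ constant.

For $g_0$ we have $|\alpha|=k$, and the Popp volume lifts to $k^{-3}$ times the Liouville measure.
Replacing $g_0$ by $g=k^{2/3}g_0$ divides $|\alpha|$ by $k$ and multiplies the volume by $k^{10/3}$.
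Thus $g$ is conservative.
Its unit speed abnormal flow is generated by $k^{-1/3}A$, and the Popp volume lifts to the invariant measure $k^{1/3}\cdot\text{Liouville}$.
The two geodesic flows are mixing \cite{AS67}.
Therefore their product is ergodic, and so is its time change.
Birkhoff's theorem shows that almost every abnormal curve is equidistributed.

Theorems~\ref{T:235}(b) and \ref{T:QE} now apply to the sub-Laplacian and to $\Delta$.
The operator $S$ commutes with $\Delta$, and $\Delta=S^6$ on its image \cite[\S3]{H25}.
So the given eigensections of $S$ are part of an orthonormal eigenbasis of $\Delta$, whose other members lie in $\ker S$.
By Proposition~\ref{P:weyl} applied to $S^6$, they have density $W(\sigma(S)^6)$ in this basis.
This number is positive, because $\sigma(S)$ is nonzero, self-adjoint, and commutes with $\sigma(\Delta)$.
Hence the exceptional set has density zero among the eigensections of $S$ as well.
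\end{proof}

\end{document}
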